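# The long-time limit of three-dimensional Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rescaled limit of an immortal Ricci flow on a closed orientable 3-manifold in the cases left open by Perelman, Bamler and Lott. With no symmetry or diameter assumption, the flow settles on one decomposition along incompressible tori, and every Seifert piece converges to a finite-area hyperbolic orbifold. We also find the sharp constant in Bamler's curvature bound. However, the decomposition need not be the canonical one. On every principal circle bundle over a closed oriented surface of genus at least two, some immortal flow has diameter at least $c\sqrt t\log t$.

## 1. Results

Let $g(t)$, $0\le t<\infty$, be a Ricci flow on a closed connected orientable 3-manifold $M$. Such a flow is called *immortal*. By [B0, BD], a Ricci flow with sufficiently precise surgery is eventually empty or a finite union of immortal flows. The basic question is whether $t^{-1}g(t)$ converges to Thurston's geometric decomposition. The best previous results are the following.

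- Perelman [P2] proved convergence on the hyperbolic pieces.
- Bamler [B0, BD] proved that $|\mathrm{Rm}|\le C/t$ and that the rest of $M$ collapses along incompressible circles and tori. His decomposition may vary with time, and the geometry of its Seifert bases is not identified.
- Lott [L1] treated flows with $\operatorname{diam}=O(\sqrt t)$. For the geometries $\mathbb H^2\times\mathbb R$ and $\widetilde{\mathrm{SL}_2}$ he obtained a hyperbolic orbifold along a sequence of times.
- Lott and Sesum [LS] showed that for warped products over a higher-genus surface, the thick part of the base becomes hyperbolic.
- Lott [L2] recently settled the flat, Nil and Sol cases. He suggests that $\operatorname{diam}=O(\sqrt t)$ whenever $M$ admits a locally homogeneous metric. He notes that the two remaining geometries are open even for circle-invariant flows.

**Theorem 1 (convergence).** *Suppose $M$ admits no flat, Nil or Sol geometry. There are complete finite-volume spaces $Y_1,\dots,Y_n$, each a 3-manifold of curvature $-\frac14$ or a 2-orbifold of curvature $-\frac12$, and points $x_i(t)\in M$, with the following properties as $t\to\infty$.*

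1. *$(M,t^{-1}g(t),x_i(t))$ converges to $Y_i$ in the pointed Gromov–Hausdorff sense, without passing to a subsequence. The rescaled distances between the $x_i(t)$ tend to infinity.*
2. *If $\dim Y_i=2$, the collapse is along a Seifert fibration whose fibres have $g(t)$-length $t^{o(1)}$. On the universal cover, the blowdowns at $x_i(t)$ converge smoothly to the soliton $2t\,g_{\mathbb H^2}+dz^2$.*
3. *Along any sequence of points whose rescaled distances from all the $x_i$ tend to infinity, a subsequence collapses along incompressible tori to a line or a half-line. Thus $M$ consists of $n$ pieces corresponding to the $Y_i$, together with copies of $T^2\times I$ and twisted $I$-bundles over the Klein bottle. For large $t$ this decomposition is independent of $t$ up to isotopy.*
4. *$\operatorname{diam}(M,g(t))\le t^{1/2+o(1)}$.*

**Theorem 2 (sharp curvature bound).** *Every immortal Ricci flow on a closed 3-manifold satisfies*
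$$\limsup_{t\to\infty}\ t\max_M|\sec_{g(t)}|\le\tfrac12 .$$
*Equality holds whenever some $Y_i$ in Theorem 1 is two-dimensional.*

**Theorem 3 (the canonical decomposition can be missed).** *Let $M$ be any principal circle bundle over a closed oriented surface $\Sigma$ of genus at least two. There is a circle-invariant immortal Ricci flow on $M$ and a constant $c>0$ with*
$$\operatorname{diam}(M,g(t))\ge c\sqrt t\,\log t\qquad\text{for all large }t.$$
*On $\Sigma\times S^1$ the flow can be taken to be a warped product, and it then has a blowdown limit, with moving base points, that is not locally homogeneous.*

Theorem 1 answers Question 1.5 and the convergence part of Question 1.8 of [B0] affirmatively (arXiv numbering). Theorem 2 contains the lower sectional bound asked for in Question 1.9. Theorem 3 answers Questions 1.6 and 1.7, on minimality of the decomposition and on the diameter, negatively. It disproves Lott's suggested diameter bound for both remaining geometries.

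We do not classify the limits in the torus regions or decide the other inequalities of Question 1.9. Nor do we prove that the examples persist under non-invariant perturbations.

The proofs rest on a matrix maximum principle for the torus regions (§3) and a pointwise entropy identity for the Seifert regions (§4). The entropy is a variant of the expander entropy of [FIN], as dimensionally reduced in [L1]. In §5 we cut $M$ where the base is exponentially thin, so that the entropy applies to the actual, non-symmetric flow. Theorem 3 is proved in §6.

## 2. Blowdown limits

From now on $\tau=\log t$ and $g$ denotes $t^{-1}g(t)$, so that
$$\partial_\tau g=-2\operatorname{Ric}-g. \tag{2.1}$$
A tensor is *tame* if it and each of its space-time derivatives are uniformly bounded. Local elliptic and parabolic estimates are applied on covers with bounded geometry. In §§2–5, $M$ is as in Theorem 1, $\tau$ is large, and constants may depend on the flow.

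**Bamler's theorem** ([B0, Corollary 1.2 and Theorem 1.4(e)], [BD, §4.4]). *The curvature of $g$ is tame. There is a constant $A_0$, and for each $\mu>0$ a constant $B_\mu$, such that at all sufficiently late times $M$ is cut by incompressible tori into pieces of three kinds.*

- *Larger and larger truncations of fixed finite-volume 3-manifolds of curvature $-\frac14$. On these, $g$ converges smoothly to the hyperbolic metric.*
- *Tubes of diameter greater than $1/\mu$, each $T^2\times I$ or a twisted $I$-bundle over the Klein bottle. On these, $g$ is $\mu$-close in $C^{[1/\mu]}$ to a locally $T^2$-invariant metric whose orbits have diameter less than $\mu$ and second fundamental form at most $B_\mu$.*
- *Seifert pieces of diameter at most $B_\mu$. On these, $g$ is $o(1)$-close in $C^{[1/\mu]}$ to a locally circle-invariant metric whose fibres have diameter $o(1)$ and geodesic curvature at most $B_\mu$. Each base orbifold has curvature bounded by $B_\mu$ and area at least $1/B_\mu$. The total area of the bases is at most $A_0$.*

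We restate this in terms of limits, passing to subsequences without comment.

**Lemma 2.1.** *The universal cover $\tilde M$ has injectivity radius bounded below. If $\tau_k\to\infty$, then $(\tilde M,g(\tau_k+\cdot),\tilde x_k,\pi_1M)$ subconverges smoothly and equivariantly to a complete eternal solution $N$ of (2.1), with a closed group $G$ of isometries. Call $\dim N/G$ the **type** of the sequence. There are three possibilities.*

- *Type 3: $N/G$ is one of the hyperbolic manifolds above.*
- *Type 2: the Lie algebra of $G$ is spanned by a nowhere vanishing Killing field, which $G$ preserves up to sign. At every time, $N/G$ is a complete 2-orbifold of area at most $A_0$.*
- *Type 1: $N=\mathbb R\times\mathbb R^2$, the identity component of $G$ is the translation group of $\mathbb R^2$, and $N/G$ is a line or a half-line.*

*Proof.* Fix $\mu$. Since the fibres are incompressible, every point of $\tilde M$ is within bounded distance of a unit ball of definite volume. Volume comparison and the Cheeger–Gromov–Taylor estimate bound the injectivity radius. Hamilton's compactness theorem gives the limit.

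If $x_k$ stays at bounded distance from the base point of a hyperbolic piece, we get type 3.

Suppose $x_k$ stays at bounded distance from a Seifert piece for some fixed $\mu$. Then $N/G$ is two-dimensional. Hence any ball of fixed radius about $x_k$ lies in a single Seifert piece, once $\mu$ is small and $k$ is large. The normalized generators of the circle action converge. Their limit has no zeros because the fibres have bounded geodesic curvature. The area bound passes to the limit because $A_0$ is independent of $\mu$.

Otherwise, for each $\mu$, every such ball eventually lies in tubes and hyperbolic cusps. A diagonal argument gives type 1. ∎

### The short direction

For $\gamma\in\pi_1M$ put $\|\gamma\|=\sup_{z\in B(\tilde x,1)}d(z,\gamma z)$. Define
$$\ell(x,\tau)=\min\{1,\min_{\gamma\ne1}\|\gamma\|\},$$
$$\ell_2(x,\tau)=\sup\{r\le1:\text{the }\gamma\text{ with }\|\gamma\|<r\text{ generate a cyclic group}\}.$$
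By Jacobi field estimates, $\|\gamma\|$, $\ell$ and $\ell_2$ change by bounded factors over bounded space-time distances. Mollifying gives a function $y$ with tame differential such that
$$|y-\log(\ell_2/\ell)|\le C.$$
Along type 3 sequences, $y$ is eventually bounded by a constant depending only on the hyperbolic pieces. Along type 2 sequences, $\ell\to0$ while $\ell_2$ stays bounded below. Along type 1 sequences, $\ell_2\to0$.

Suppose $\|\gamma\|$ is small. In a time-independent chart, over a unit time interval, write $\gamma(z)=z+\xi(z)$. The isometry equation gives $\xi=O(\|\gamma\|)$ with all derivatives. For every tame $\gamma$-invariant tensor $T$, Taylor expansion gives, again with all derivatives,
$$X_\gamma:=\tfrac12\big(\exp_z^{-1}\gamma z-\exp_z^{-1}\gamma^{-1}z\big)=\xi+O(\|\gamma\|^2),\qquad L_\xi T=O(\|\gamma\|^2). \tag{2.2}$$

If $\gamma_k\neq1$ and $\|\gamma_k\|\to0$, then $X_{\gamma_k}/\|\gamma_k\|$ subconverges to a nonzero element of the Lie algebra of $G$. By Lemma 2.1 this field has no zeros. Moreover $\gamma_k$ lies in the fundamental group of a regular circle or torus fibre, where $\|\cdot\|$ is comparable near zero to a Euclidean norm.

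Consequently, if $y_0$ is large, the following holds on $\Omega=\{y\ge y_0\}$. The shortest element $\zeta$ is unique up to inversion and locally constant. The field $X=X_\zeta$ is defined up to sign on $\Omega$, has length comparable to $\ell$, and has all derivatives $O(\ell)$.

Take $y_0$ so large that type 3 sequences eventually avoid $\Omega$, and put
$$S_\delta=\Omega\cap\{\ell_2\ge\delta\}.$$
The type 2 sequences are exactly those that eventually lie in some $S_\delta$. At late times, a bounded space-time neighbourhood of $S_\delta$ lies in some $S_{\delta'}$. Finally,
$$\operatorname{vol}B(x,1)\le C\ell\ \text{ on }\Omega,\qquad \operatorname{vol}B(x,1)\ge c_\delta\ell\ \text{ on }S_\delta. \tag{2.3}$$
The first bound holds because $\zeta$ has infinite order. The second follows from the Seifert description.

## 3. Flows with two Killing fields

A *neck flow* is a complete solution of (2.1) on $\mathbb R\times\mathbb R^2$ that has tame curvature and is invariant under translations of $\mathbb R^2$. Let $s$ be arclength orthogonal to the orbits and $P$ their shape operator. Put
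$$Q=\nabla_sP,\qquad q=|P|^2,\qquad H=(\operatorname{tr}P)\,\partial_s .$$
The principal sectional curvatures are $-\det P$ and the eigenvalues of $-(Q+P^2)$. This Riccati equation on a complete line shows that $P$ is tame.

**Proposition 3.1.** *Every ancient neck flow satisfies $q\le\frac12$ and $|\sec|\le\frac12$.*

The bound on $q$ is essentially that of [LS].

*Proof.* Replace $\partial_\tau$ by $\partial_\tau-L_H$. Then $ds$ grows at logarithmic rate $q-\frac12$, and the matrix $\mathsf G$ of the orbit metric satisfies
$$\tfrac12\mathsf G^{-1}\partial_s\mathsf G=P,\qquad \tfrac12\mathsf G^{-1}\partial_\tau\mathsf G=Q-\tfrac12 I.$$
On endomorphisms use the metric connection $\nabla_s=\partial_s+[P,\cdot]$, $\nabla_\tau=\partial_\tau+[Q,\cdot]$. Commuting derivatives gives
$$\nabla_\tau P=\nabla_sQ-(q-\tfrac12)P,\qquad[\nabla_\tau,\nabla_s]=-(q-\tfrac12)\nabla_s+[[P,Q],\cdot].$$
With $\Box=\nabla_\tau-\nabla_s^2$, it follows that
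$$\Box P^2=(1-2q)P^2-2Q^2,\qquad \Box Q=(1-2q)Q-2\langle P,Q\rangle P-[[Q,P],P].$$
In particular $\Box q\le q-2q^2$. The tensor $Z=Q+\frac12P^2+\frac12qI$ satisfies
$$\Box Z=(1-2q)Z-2\langle P,Q\rangle P-[[Q,P],P]-Q^2-|Q|^2I .$$

In any orthonormal basis write
$$P=\begin{pmatrix}a&p\\p&b\end{pmatrix},\qquad Q=\begin{pmatrix}\alpha&r\\r&\beta\end{pmatrix}.$$
Then $Z_{11}=\alpha+a^2+\frac12b^2+\frac32p^2$ and $[[Q,P],P]_{11}=2p^2(\alpha-\beta)-2pr(a-b)$. Expanding, we find
$$(\Box Z)_{11}-Z_{11}+2Z_{11}^2=-(\beta+ab-p^2)^2-(r+pa+pb)^2-2r^2-\tfrac12(b^2+p^2)^2 .$$
So the top eigenvalue $\lambda$ of $Z$ satisfies $\Box\lambda\le\lambda-2\lambda^2$ in the barrier sense.

Compare with the ODE $\lambda'=\lambda-2\lambda^2$, starting at times tending to $-\infty$. This gives $q\le\frac12$ and $Z\le\frac12I$. The equations for $P$ and $Q$ are invariant under $(P,Q)\mapsto(-P,-Q)$, so also $-Q+\frac12P^2+\frac12qI\le\frac12I$. Since $0\le P^2\le qI$, the eigenvalues of $Q+P^2$ lie in $[-\frac12,\frac12]$. Finally $|\det P|\le q/2\le\frac14$. ∎

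## 4. Flows with one Killing field

### The reduced equations

First let $X$ be an exact, time-independent, nowhere vanishing Killing field of a solution of (2.1). Put
$$e=X/|X|,\quad u=\log|X|,\quad h=g-e^\flat\otimes e^\flat,\quad \phi=*(e^\flat\wedge de^\flat),$$
$$K=\sec(e^\perp)+\tfrac34\phi^2,\qquad \sigma=2K+1-|\nabla u|^2,\qquad dA=e^{-u}d\mathrm{vol}.$$
On the quotient, $h$ is the metric, $K$ is its curvature, and $dA$ corresponds to area. Let $\operatorname{div}$ be the divergence with respect to $dA$, and put
$$\Delta=\operatorname{div}\nabla,\qquad D=\partial_\tau-L_{\nabla u},\qquad \Box=D-\Delta.$$

The submersion formulas give $\operatorname{Ric}(e,e)=-\Delta u-|\nabla u|^2+\frac12\phi^2$, and the horizontal part of $\operatorname{Ric}$ is $(K-\frac12\phi^2)h-\nabla^2u-du\otimes du$. The standard reduced flow equations (cf. [L1]) are
$$\Box u=-\tfrac12\phi^2-\tfrac12, \tag{4.1}$$
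$$Dh=-(2K+1-\phi^2)h+2\,du\otimes du,\qquad D\,dA=-(\sigma-\phi^2)\,dA, \tag{4.2}$$
$$\Box\phi=\big(2\Delta u-2|\nabla u|^2+2K-\tfrac32\phi^2+\tfrac12\big)\phi. \tag{4.3}$$
The variation of scalar curvature and Bochner's formula give
$$\Box(2K)=2K(2K+1-\phi^2)-\Delta\phi^2+2(\Delta u)^2-2|\nabla_h^2u|^2-4K|\nabla u|^2,$$
$$\Box|\nabla u|^2=(1-\phi^2)|\nabla u|^2-2|\nabla u|^4-2|\nabla_h^2u|^2-\langle\nabla u,\nabla\phi^2\rangle .$$
Subtracting,
$$\Box\sigma=-\sigma+\sigma^2+|\nabla u|^4+2(\Delta u)^2-\Delta\phi^2+\langle\nabla u,\nabla\phi^2\rangle+(|\nabla u|^2-2K)\phi^2. \tag{4.4}$$

### An entropy identity

**Lemma 4.1.** *Assume that $K$, $\nabla u$ and $\phi$ are tame. Let $f$ be a tame invariant function that at each time solves*
$$2\Delta f-|\nabla f|^2+\sigma-\tfrac12\phi^2=f. \tag{4.5}$$
*Put $T=\operatorname{Ric}+\nabla^2(f+u)+\frac12h$ and $\mathcal E=2|T|^2+\frac12\phi^2$. Then*
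$$\partial_\tau(e^{-f}dA)=\big(-\mathcal Ee^{-f}+\operatorname{div}W\big)\,dA, \tag{4.6}$$
*where $W$ is tame and is given by a universal local expression.*

*If the data descend to a complete finite-area orbifold, then*
$$\int\big(f^2+|\nabla f|^2+\sigma^2+|\nabla u|^4+(\Delta u)^2+\phi^2\big)dA\le C\int\mathcal E\,dA. \tag{4.7}$$
*Moreover, $\mathcal V=\int e^{-f}dA$ and $\mathcal V_0=-2\int K\,dA$ satisfy*
$$\mathcal V-\mathcal V_0=\int\big(e^{-f}-1+f+|\nabla f|^2+|\nabla u|^2+\tfrac12\phi^2\big)dA. \tag{4.8}$$

*Proof.* Put $F=f+u$, $\operatorname{Ric}_F=\operatorname{Ric}+\nabla^2F$ and $R_F=R+2\Delta_gF-|\nabla F|^2$. Since $R=2K-2\Delta u-2|\nabla u|^2-\frac12\phi^2$, equation (4.5) says $f=R_F+1$.

Let a dot denote $\partial_\tau-L_{\nabla F}$, so that $\dot g=-2\operatorname{Ric}_F-g$. Let $\nu$ be the logarithmic derivative of the measure $e^{-F}d\mathrm{vol}=e^{-f}dA$, and let $\operatorname{div}_F$ be the divergence for this measure. The variation formula underlying Perelman's $\mathcal F$-functional [P1] is
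$$\dot R_F=-\langle\operatorname{Ric}_F,\dot g\rangle+\operatorname{div}_F(\operatorname{div}_F\dot g-2\nabla\nu).$$
Since $\dot u=\frac12\dot g(e,e)$, we have $-\nu=\dot f+\operatorname{tr}_h\operatorname{Ric}_F+1$. Therefore, modulo $\operatorname{div}_F$ of tame fields,
$$-\nu\equiv2|\operatorname{Ric}_F|^2+\operatorname{tr}\operatorname{Ric}_F+\operatorname{tr}_h\operatorname{Ric}_F+1=2|T|^2+T(e,e).$$
Also
$$T(e,e)=-\Delta u+\langle\nabla f,\nabla u\rangle+\tfrac12\phi^2=-\operatorname{div}_F\nabla u+\tfrac12\phi^2. \tag{4.9}$$
This proves (4.6).

On a complete finite-area orbifold, divergences of tame fields integrate to zero. Integrating (4.5) gives (4.8).

The horizontal part of $T$ is
$$\big(K+\tfrac12-\tfrac12\phi^2\big)h-du\otimes du+\nabla_h^2f. \tag{4.10}$$
Its trace and (4.5) give
$$f-\Delta f+|\nabla f|^2=\operatorname{tr}_hT+\tfrac12\phi^2.$$
Multiply by $fe^{-f}$ and integrate. This bounds $\int(f^2+|\nabla f|^2)$ by $C\int\mathcal E$. The same equation then bounds $\Delta f$ in $L^2$. Next, (4.5) bounds $\sigma$, and Bochner's formula bounds $\nabla_h^2f$. The trace-free part of (4.10) now bounds $|\nabla u|^2$ in $L^2$, and (4.9) bounds $\Delta u$. This proves (4.7). ∎

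### Transfer to the actual flow

On $\Omega$, define $u,h,\phi,K,\sigma,dA,\Delta,D$ by the same formulas, using the field $X$ of §2. Let $\chi$ be a cutoff function of $y$, supported in $\Omega$ and equal to 1 where $y\ge y_0+1$. On the closed manifold $M$ solve, at each time,
$$2\Delta_gf-2\chi\langle\nabla u,\nabla f\rangle-|\nabla f|^2+\chi(\sigma-\tfrac12\phi^2)=f. \tag{4.11}$$
The substitution $w=e^{-f/2}$ makes this equation semilinear, with positive constant sub- and supersolutions. So a solution exists, with $|f|\le\sup|\chi(\sigma-\frac12\phi^2)|$. It is unique by the maximum principle. The linearization has zeroth-order term $-1$, so its inverse is uniformly bounded on $L^\infty$. The implicit function theorem and Schauder estimates show that $f$ is tame. Where $\chi=1$, it solves (4.5).

*Where $\chi=1$, all the pointwise identities above hold with errors $O(\ell)$, together with their derivatives.*

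To see this, fix a point and choose time-independent coordinates in which $\xi/\ell=\partial_3$, with $\ell$ evaluated at that point. Replace $f$ and the coefficients of $g$ by their values on $\{x_3=0\}$, and replace $X/\ell$ by $\partial_3$. By (2.2), this changes the data by $O(\ell)$ with all derivatives. The new data are exactly invariant and solve (2.1) and (4.5) up to $O(\ell)$. The computations above therefore apply with that error.

**Proposition 4.2.** *Every type 2 limit has $K=-\frac12$, $\nabla u=0$, $\phi=0$ and $\partial_\tau u=-\frac12$. Thus $N/G$ is a static finite-area hyperbolic orbifold, and $N$ is the soliton $\mathbb H^2\times\mathbb R$.*

*Proof.* Along a type 2 sequence, $y\to\infty$. So $f$ subconverges to a tame solution of (4.5) on $N/G$, defined for all $\tau\in\mathbb R$.

The area is at most $A_0$, so $\mathcal V$ is bounded. By (4.6), $\mathcal V'=-\int\mathcal Ee^{-f}dA$. The quantity $\mathcal V_0$ is constant, because on a surface the variation of $K\,dA$ is a divergence.

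There are sequences of times tending to $+\infty$ and to $-\infty$ along which $\int\mathcal E\,dA\to0$. By (4.7), (4.8) and the area bound, $\mathcal V\to\mathcal V_0$ along both. Monotonicity gives $\mathcal V\equiv\mathcal V_0$.

Now (4.8) gives $f=0$, $\nabla u=0$ and $\phi=0$, and (4.5) gives $K=-\frac12$. Equations (4.1) and (4.2) give the time dependence. The Seifert pieces are $\pi_1$-injective, so $N$ is simply connected. ∎

**Proof of Theorem 2.** We may assume that $M$ is connected and orientable. In the flat, Nil and Sol cases, [L2] shows that the rescaled diameter is bounded and that the blowdowns converge to the corresponding soliton. These solitons have $|\sec|\le\frac14$ in our normalization.

In all other cases, take a limit at points of maximal $|\sec|$. Its sectional curvatures lie in $[-\frac12,\frac12]$ by Lemma 2.1 and Propositions 3.1 and 4.2. A type 2 limit attains $-\frac12$. ∎

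## 5. Proof of Theorem 1

Proposition 4.2 still allows the hyperbolic orbifolds to wander, pinch and reopen forever. We exclude this by proving that their speed is integrable in $\tau$. If there are no type 2 sequences, only Step 2 and the end of Step 7 are needed.

### Step 1: the fibres shrink exponentially

By the Margulis lemma there is $r_0>0$ such that every finite-area orbifold of curvature $-\frac12$ contains an embedded hyperbolic disc of radius $2r_0$. Call $x$ an *$\eta$-core point* if $B(x,r_0)$ is $\eta$-close to the hyperbolic $r_0$-disc in the pointed Gromov–Hausdorff sense.

Choose $\eta_0$ so small that lines, half-lines and the three-dimensional hyperbolic pieces have no $3\eta_0$-core points. Then every sequence of $2\eta_0$-core points has type 2. So at late times all such points lie in a fixed $S_{\delta_0}$.

Let $(x_k,\tau_k)\in S_\delta$ with $\tau_k\to\infty$. By Proposition 4.2, there are $\eta_0$-core points $z_k$ at time $\tau_k-1$ with
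$$u(z_k,\tau_k-1)=u(x_k,\tau_k)+\tfrac12+o(1).$$
The sequence was arbitrary, so we can iterate backwards in unit steps to a fixed time. This gives
$$u=-\tfrac\tau2+o(\tau),\qquad y=\tfrac\tau2+o(\tau)\qquad\text{uniformly on each }S_\delta. \tag{5.1}$$

### Step 2: diameter and area

There is a vector field $H$ on each time slice, bounded in $C^1$, that converges along every type 1 sequence to the field $H$ of §3. To construct it where $\ell_2$ is small, take $\nabla\log|X_\alpha\wedge X_\beta|$ for a reduced basis $\alpha,\beta$ of the torus group. Near a Klein bottle, average over the double cover. Patch these fields with a partition of unity, and cut off where $\ell_2$ is not small.

In a type 1 limit, minimizing geodesics of $M$ of length at least 1 become orthogonal to the orbits. There, by Proposition 3.1,
$$-\operatorname{Ric}(\partial_s,\partial_s)-\tfrac12=\partial_s\operatorname{tr}P+q-\tfrac12\le\partial_s\operatorname{tr}P.$$
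So for each $\varepsilon>0$ there is $\delta>0$ such that, at late times, every such unit-speed geodesic $\gamma$ satisfies
$$-\operatorname{Ric}(\gamma',\gamma')-\tfrac12\le\langle H,\gamma'\rangle'+\varepsilon\qquad\text{where }\ell_2<\delta .$$
By Bamler's theorem, $\{\ell_2\ge\delta\}$ is covered by a bounded number of unit balls. A minimizing geodesic spends bounded length there. Hence every distance $d$ satisfies $d'\le C_\varepsilon+\varepsilon d$, and $\operatorname{diam}(M,g)\le e^{o(\tau)}$. This proves part 4.

For fixed $\mu$, the number of Seifert pieces is bounded. So is the number of tubes, by volume comparison at their ends. Each tube or cusp has length at most $C(1+\operatorname{diam})$. Thus $M$ is covered by $e^{o(\tau)}$ unit balls, and (2.3) gives
$$\int_\Omega dA\le e^{o(\tau)}. \tag{5.2}$$

### Step 3: an exponentially thin cut

By (5.1), every sequence in the region $\{|y-\frac\tau4|\le\frac\tau8+1\}$ has type 1. In the limit, use the notation of §3 with $e$ as the first basis vector. Then
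$$|\nabla u|^2=a^2,\qquad \phi^2=4p^2,\qquad K=-\operatorname{div}(b\,\partial_s)=-\operatorname{div}(H-\nabla u).$$
Proposition 3.1 gives $K\ge-\frac12+3p^2$ and $a^2+2p^2\le\frac12$. Therefore
$$\sigma-\phi^2=\tfrac43K+\big(\tfrac23K+1-a^2-4p^2\big)\ge\tfrac43K+\tfrac16 .$$
So in this region of the actual flow, at late times,
$$D\,dA\le\big(-\tfrac17+\tfrac43\operatorname{div}(H-\nabla u)\big)dA .$$

Let $\psi$ be $\operatorname{sech}(\theta(y-\frac\tau4))$, cut off between $|y-\frac\tau4|=\frac\tau8$ and $\frac\tau8+1$. Then $|\partial_\tau\psi|+|\nabla\psi|\le C\theta\psi+Ce^{-\theta\tau/8}$. Integration by parts and (5.2) give
$$\frac d{d\tau}\int\psi\,dA\le-\big(\tfrac17-C\theta\big)\int\psi\,dA+e^{-\theta\tau/8+o(\tau)} .$$
For a small fixed $\theta>0$, it follows that $\int\psi\,dA\le Ce^{-c\tau}$.

Let $\omega$ be a cutoff function of $y-\frac\tau4$, equal to 0 for $y\le\frac\tau4$ and to 1 for $y\ge\frac\tau4+1$. At late times $\omega=1$ on each $S_\delta$. On the support of $\omega$ we have $\ell\le Ce^{-\tau/4}$. Hence
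$$\int\big(|\partial_\tau\omega|+|\nabla\omega|+\omega\ell\big)\,dA\le Ce^{-c\tau}. \tag{5.3}$$
So we may integrate the identities of §4 against $\omega\,dA$ as on a closed surface, with errors $O(e^{-c\tau})$.

### Step 4: integral estimates

Below, *integrable* means integrable in $\tau$ near $+\infty$. By (4.6) and (5.3),
$$\frac d{d\tau}\int\omega e^{-f}dA=-\int\omega\,\mathcal Ee^{-f}dA+O(e^{-c\tau}).$$
Thus $\int\omega\,dA$ is bounded and $\int\omega\mathcal E\,dA$ is integrable. The proof of (4.7) then shows that
$$\int\omega\big(\sigma^2+|\nabla u|^4+(\Delta u)^2+\phi^2\big)dA\quad\text{is integrable.} \tag{5.4}$$

Equation (4.3) is linear in $\phi$ with bounded potential. Suppressing $dA$, it gives
$$\frac d{d\tau}\int\omega\phi^2\le-2\int\omega|\nabla\phi|^2+C\int\omega\phi^2+Ce^{-c\tau},$$
$$\frac d{d\tau}\int\omega|\nabla\phi|^2\le-\int\omega(\Delta\phi)^2+C\int\omega(\phi^2+|\nabla\phi|^2)+Ce^{-c\tau}.$$
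So $\int\omega(|\nabla\phi|^2+(\Delta\phi)^2)\,dA$ is integrable too.

Every term on the right of (4.4) other than $-\sigma$ is now absolutely integrable against $\omega\,dA\,d\tau$. By Kato's inequality and (4.2), $I=\int\omega|\sigma|\,dA$ satisfies $I'\le-I+\varepsilon(\tau)$ with $\varepsilon$ integrable. Hence
$$\int\omega|\sigma|\,dA\quad\text{is integrable.} \tag{5.5}$$

### Step 5: pointwise estimates

We claim that for each $\delta$,
$$\sup_{S_\delta}\big(|\sigma|+|\nabla u|^2+\phi^2\big)\quad\text{is integrable}, \tag{5.6}$$
where the supremum is taken at time $\tau$.

Let $B\subset\tilde M$ be a ball of small fixed radius centred over a point $x\in S_\delta$. Its projection to $M$ has multiplicity at most $C/\operatorname{vol}B(x,1)$. By (2.3), every function $F\ge0$ on $\Omega$ satisfies
$$\int_BF\,d\mathrm{vol}\le C_\delta\int\omega F\,dA. \tag{5.7}$$

Estimate (5.4) controls $|\nabla u|^4$, but we need $|\nabla u|^2$. For this we use the truncation method of [BG]. Let $m$ be a median of $u$ on $B$, and let $u_j$ be $u-m$ truncated at $\pm j$, for real $j>0$. Integration by parts gives
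$$\int\omega|\nabla u_j|^2dA\le jJ,\qquad J:=\int\omega|\Delta u|\,dA+Ce^{-c\tau}.$$
Since $\int\omega\,dA$ is bounded, $J^2$ is integrable by (5.4).

By (5.7) and the Sobolev–Poincaré inequality, $\|u_j\|^2_{L^4(B)}\le CjJ$. So the subset of $B$ where $|u-m|\ge j$ has volume at most $C\min\{1,J^2/j^2\}$. Integrating in $j$ gives $\|u-m\|_{L^1(B)}\le CJ$. The interior elliptic estimate yields
$$\|\nabla u\|^2_{L^2(\frac12B)}\le CJ^2+C\int\omega(\Delta u)^2dA .$$
The right side is integrable and independent of $x$.

Now apply interior parabolic estimates on cylinders of fixed size. These cylinders lie in some $S_{\delta'}$, and averaging over a bounded time interval preserves integrability.

- By (4.3), (5.4) and (5.7), $\sup_{S_\delta}|\phi|^2_{C^2}$ is integrable.
- Differentiating (4.1) gives a linear parabolic system for $du$ with tame coefficients and source $-\phi\,d\phi+O(\ell)$. So $\sup_{S_\delta}|du|^2_{C^1}$ is integrable.
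- Regard (4.4) as a linear equation for $\sigma$ with potential $\sigma-1$. By the previous two items its source has integrable supremum. The local $L^1$ to $L^\infty$ estimate, (5.5) and (5.7) show that $\sup_{S_\delta}|\sigma|$ is integrable.

This proves (5.6). By (4.2), $\sup_{S_\delta}|Dh|$ is integrable.

### Step 6: distances converge

Call an integral curve of $-\omega\nabla u$ a *trajectory*. We claim that for all $\delta$ and $R$ there is an integrable function $\varepsilon_{\delta,R}$ such that any two trajectories satisfy, at almost every time,
$$\Big|\frac d{d\tau}d\big(x(\tau),x'(\tau)\big)\Big|\le\varepsilon_{\delta,R}(\tau)\quad\text{when }x(\tau)\in S_\delta\text{ and }d(x,x')\le R. \tag{5.8}$$

Let $\gamma$ be a minimizing geodesic between them, of length $d$. Let $z$ be a point on a lift of $\gamma$, and $z'$ the farther endpoint of that lift. Minimality in $M$ gives
$$d(z',\zeta^{\pm1}z)\ge d(z',z)\ge d/2.$$
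Semiconcavity of the squared distance then gives $|\langle\gamma',e\rangle|\le C\ell/d$ at $z$. Since $g=h+e^\flat\otimes e^\flat$,
$$\int_\gamma|Dg(\gamma',\gamma')|\le R\sup_\gamma|Dh|+C\ell .$$
Both terms have integrable bounds, which proves (5.8).

### Step 7: conclusion

By (5.8) and a continuity argument, a trajectory that starts at an $\eta_0$-core point at a late enough time remains a $2\eta_0$-core point forever. Call it a *core trajectory*.

For each $R$, the flow of $-\omega\nabla u$ between two late times distorts distances in the $R$-ball about a core trajectory by $o(1)$. This holds both forwards and backwards, however far apart the two times are. So the pointed spaces are Cauchy in the pointed Gromov–Hausdorff topology. By Proposition 4.2, they converge to a finite-area hyperbolic orbifold.

By (5.8), the distance between two core trajectories either converges or tends to infinity. Call them equivalent in the first case. Each class accounts for a definite amount of base area, so the bound $A_0$ leaves only finitely many classes. Choose representatives $x_i(\tau)$, with limits $Y_i$.

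Every type 2 sequence stays at bounded distance from one of the $x_i$. Indeed, by Proposition 4.2 we may move it a bounded distance to $\eta_0$-core points $(z_k,\tau_k)$. After passing to a subsequence, the trajectories through the $z_k$ are all equivalent to the same $x_i$. The $2\eta_0$-core points of $Y_i$ form a bounded set. So the limiting distances of these trajectories from $x_i$ are at most some $R$ independent of $k$. Applying (5.8) backwards gives $d(z_k,x_i(\tau_k))\le R+1$ for large $k$.

Add the base points of the three-dimensional hyperbolic pieces to the list. This proves part 1. Part 2 follows from Proposition 4.2 and (5.1).

A sequence diverging from all the $x_i$ has neither type 2 nor type 3, so it has type 1. For fixed $\mu$, all of Bamler's Seifert pieces lie within bounded distance of the $x_i$. Cutting sufficiently far out in the cusps of the $Y_i$ therefore leaves only tubes. The cutting tori at nearby times are isotopic, so the isotopy class of the decomposition is eventually constant. This proves part 3. ∎

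## 6. Proof of Theorem 3

We give the fibres very different lengths on the two sides of a short separating geodesic. The gradient of $u$ stretches the collar, and this cuts off the diffusion that would equalize the lengths. The mechanism resembles collar degeneration in the Teichmüller harmonic map flow [RTZ].

We use a standard fact about collapse ([CFG]; compare [LS, Lemma 2.11]).

**(S)** Consider metrics on $\Sigma$ with uniform bounds on the curvature and its derivatives, and points $x_k$ with $\operatorname{inj}(x_k)\to0$. Then larger and larger neighbourhoods of $x_k$ are annuli. Their universal covers subconverge smoothly to a complete metric $ds^2+a(s)^2d\theta^2$ on $\mathbb R^2$, and $\operatorname{inj}/\operatorname{inj}(x_k)$ converges smoothly to $a/a(0)$. The same holds over bounded time intervals for families of metrics with tame velocity.

### Initial data

Fix a connection form $\vartheta$ on $M$. For each large $k$ we choose a metric
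$$h_k+\kappa_k^2e^{2U_k}\vartheta^2$$
at $\tau=0$, as follows.

The metric $h_k$ has curvature $-\frac12$. It has a separating simple closed geodesic so short that its collar contains all points at signed distance $|s|\le k^2$, with $\operatorname{inj}\le1/k$ there.

Put $U_k=k\rho(s/k^2)$, where $\rho$ is a fixed smooth nondecreasing function equal to $\pm1$ on $\pm[1,\infty)$. Extend $U_k$ by $\pm k$ to the two sides. All derivatives of $U_k$ tend to zero.

Finally, take the constant $\kappa_k>0$ so small that
$$|\phi|_{C^k}\le1/k,\qquad \kappa_ke^k\int_\Sigma|d\vartheta|\le e^{-k}.$$

The flows are circle-invariant, so §4 applies exactly, with $X$ the generator of the action. We work on $\Sigma$, in the gauge where $D$ is the time derivative. Put $U=u+\frac\tau2-\log\kappa_k$. Then
$$\Box U=-\tfrac12\phi^2,\qquad U\le k .$$

### Step 1: uniform bounds for all time

Let $\Lambda=\max\{|\sec|,|\nabla u|,|\phi|\}$. Initially $\Lambda\le\frac12+o(1)$ as $k\to\infty$. Consider the maximal time interval on which the flow exists and $\Lambda\le2$. There, Shi's estimates and the Killing equation show that $K$, $\nabla u$ and $\phi$ are tame, uniformly in $k$. So is the solution $f$ of (4.5) on $\Sigma$, constructed as for (4.11).

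Initially $f\to0$ uniformly and the area equals $\mathcal V_0=4\pi|\chi(\Sigma)|$. Since $\mathcal V$ is nonincreasing, the integral in (4.8) tends to zero, uniformly on the whole time interval.

Take any points $(x_k,\tau_k)$ in these intervals, and pass to a limit.

- If $\operatorname{inj}(x_k)$ stays bounded below, (4.8) and (4.5) show that the limit is a static hyperbolic surface with $\nabla u=0$ and $\phi=0$.
- If $\operatorname{inj}(x_k)\to0$, then by (S) the limit of the local covers is a neck flow. If $\tau_k\to\infty$, it is ancient, and Proposition 3.1 gives $|\sec|\le\frac12$ and $|\nabla u|^2+\frac12\phi^2\le\frac12$. If $\tau_k$ stays bounded, it starts from $\mathbb H^2\times\mathbb R$ with $X$ parallel. It remains so by uniqueness of complete Ricci flows with bounded curvature [CZ].

In all cases $\Lambda\le1+o(1)$. So for large $k$ the bound $\Lambda=2$ is never reached. The flow is immortal, and the uniform bounds hold for all time.

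### Step 2: the twist decays

Put $m=e^{-u}\phi$. Equations (4.1)–(4.3) give
$$D(m\,dA)=\operatorname{div}(\nabla m+2m\nabla u)\,dA .$$
So $\int|m|\,dA$ is nonincreasing. Its initial value is $\int|d\vartheta|$, and $e^u\le\kappa_ke^{k-\tau/2}$. Hence
$$\int|\phi|\,dA\le e^{-k-\tau/2}.$$
Since $\nabla\phi$ is bounded, volume comparison gives $|\phi|^3\min\{1,\operatorname{inj}\}^2\le Ce^{-k-\tau/2}$ at every point. For large $k$ it follows that
$$\phi^2\le e^{-k/2-\tau/6}\qquad\text{wherever }\operatorname{inj}\ge k^{-1}e^{-\tau/8}. \tag{6.1}$$

### Step 3: a barrier

Let $v=\log\operatorname{inj}$. In a limit as in (S) we have $\Delta\log a=-K$, and (4.2) gives $D\log a=-K-\frac12+\frac12\phi^2$. By compactness there are $v_0<0$ and $C$, independent of $k$, such that on $\{v<v_0\}$ the function $v$ is smooth and
$$|\nabla v|+|\Box v|\le C,\qquad\Box v\le-\tfrac25+\tfrac12\phi^2 .$$

Let $\bar v\le v$ be a smooth nondecreasing function of $v$, equal to $v$ for $v\le v_0-2$ and constant for $v\ge v_0-1$. For a small fixed $\alpha\in(0,1)$, put $\Psi=e^{-\alpha\bar v}$ and $\mu=\alpha/8$. Then
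$$\Box\Psi\ge2\mu\Psi-C_1\qquad\text{wherever }\phi^2\le\tfrac1{10},$$
with $C_1$ independent of $k$. Define
$$\varepsilon=k^{-\alpha},\qquad\lambda=\sqrt\mu/4,\qquad\eta=\operatorname{sech}(\lambda U),$$
$$b=\varepsilon e^{-\mu\tau}\Psi+\frac18+\frac{(C_1+1)\varepsilon}{\mu}\big(1-e^{-\mu\tau}\big).$$
For large $k$, the last two terms of $b$ sum to at most $\frac14$.

*We claim that $\eta<b$ for all time.* At $\tau=0$, we have $b>1$ where $\operatorname{inj}\le1/k$. Elsewhere $\eta=\operatorname{sech}(\lambda k)<\frac18$.

Suppose there is a first point of contact. There $\Box(b-\eta)\le0$ and $b\le1$. The bound $b\le1$ forces $\operatorname{inj}\ge k^{-1}e^{-\tau/8}$. So (6.1) gives $\phi^2<\varepsilon e^{-\mu\tau}\le\frac1{10}$. At this point,
$$\Box b\ge\mu\varepsilon e^{-\mu\tau}\Psi+\varepsilon e^{-\mu\tau},\qquad\Box\eta\le\lambda^2\eta(2\eta^2-1)|\nabla u|^2+\phi^2 .$$
If $\eta\le\frac12$, the first term in the bound for $\Box\eta$ is nonpositive. If $\eta>\frac12$, that term is at most $4\lambda^2=\mu/4$, while $\varepsilon e^{-\mu\tau}\Psi\ge\frac14$. In both cases $\Box(b-\eta)>0$, a contradiction.

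Where $U=0$ we have $\eta=1$, and so $\varepsilon e^{-\mu\tau}\Psi\ge\frac34$. For large $k$ this means
$$\operatorname{inj}\le Ck^{-1}e^{-\tau/8}\qquad\text{on }\{U=0\}. \tag{6.2}$$

### Step 4: the zero set never disappears

By the Margulis lemma, choose $r_1>0$ such that every complete finite-area surface of curvature $-\frac12$ has a point with $\operatorname{inj}>2r_1$, and so does each side of our separating geodesic. For large $k$, initially $U$ takes both signs on $\{\operatorname{inj}\ge r_1\}$.

For large $k$, if $U$ takes a given sign on $\{\operatorname{inj}\ge r_1\}$ at some time $\tau$, then it does so at every time in $[\tau,\tau+1]$. Otherwise take a sequence of failures with $k\to\infty$, based at points with that sign. By Step 1 the limit is a connected static finite-area hyperbolic surface, which contains a point with $\operatorname{inj}>2r_1$. By (6.2), the region approximating any compact part of its space-time eventually contains no zero of $U$. So $U$ has the given sign near that point throughout the interval, a contradiction.

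Fix a large $k$. By induction $U$ takes both signs, and hence has a zero, at every time.

### Step 5: conclusion

By (6.2), at every time some unit ball of $\Sigma$ has area at most $Ce^{-\tau/8}$. The area of $\Sigma$ is bounded below, by Gauss–Bonnet and the curvature bound. Volume comparison gives
$$c\le\operatorname{area}\Sigma\le Ce^{C\operatorname{diam}\Sigma}e^{-\tau/8}.$$
Hence $\operatorname{diam}(M,g)\ge\operatorname{diam}(\Sigma,h)\ge c\tau$ for large $\tau$. Undoing the normalization gives $\operatorname{diam}(M,g(t))\ge c\sqrt t\log t$. Shifting the initial time from $t=1$ to $t=0$ does not affect this.

It remains to find the inhomogeneous limit. On $\Sigma\times S^1$ take $\vartheta$ to be the product connection. Then the flow is a warped product, $\phi\equiv0$ and $|U|\le k$.

Suppose that $\max|\nabla u|\to0$. By (4.2), the identity map from $h(0)$ to $h(\tau)$ would be $e^{o(\tau)}$-quasiconformal. But by (6.2) and (S), $h(\tau)$ contains an annulus of modulus at least $ce^{\tau/8}$. This annulus is essential, because the collapsing tori are incompressible. Essential annuli in the fixed surface $(\Sigma,h(0))$ have bounded modulus, so this is a contradiction.

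So some blowdown limit has $\nabla u\ne0$. By Proposition 4.2 it has type 1, and its metric is
$$ds^2+a(s)^2d\theta^2+w(s)^2dz^2,$$
where $w=e^U$ is nonconstant and bounded between positive constants. If this metric were locally homogeneous, the principal sectional curvature $-w''/w$ would be constant. No such function $w$ exists on $\mathbb R$. ∎

## References

- **[B0]** R. Bamler, *Long-time behavior of 3-dimensional Ricci flow: introduction*, Geom. Topol. 22 (2018), 757–774; arXiv:1411.6658.
- **[BD]** R. Bamler, *Long-time behavior of 3-dimensional Ricci flow, D: Proof of the main results*, Geom. Topol. 22 (2018); arXiv:1411.6642.
- **[BG]** L. Boccardo and T. Gallouët, *Non-linear elliptic and parabolic equations involving measure data*, J. Funct. Anal. 87 (1989).
- **[CFG]** J. Cheeger, K. Fukaya and M. Gromov, *Nilpotent structures and invariant metrics on collapsed manifolds*, J. Amer. Math. Soc. 5 (1992), 327–372.
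- **[CZ]** B.-L. Chen and X.-P. Zhu, *Uniqueness of the Ricci flow on complete noncompact manifolds*, J. Differential Geom. 74 (2006).
- **[FIN]** M. Feldman, T. Ilmanen and L. Ni, *Entropy and reduced distance for Ricci expanders*, J. Geom. Anal. 15 (2005).
- **[L1]** J. Lott, *Dimensional reduction and the long-time behavior of Ricci flow*, Comment. Math. Helv. 85 (2010), 485–534.
- **[L2]** J. Lott, *Under Ricci flow, a 3-torus goes flat*, arXiv:2608.30027.
- **[LS]** J. Lott and N. Sesum, *Ricci flow on three-dimensional manifolds with symmetry*, Comment. Math. Helv. 89 (2014); arXiv:1102.4384.
- **[P1]** G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.
- **[P2]** G. Perelman, *Ricci flow with surgery on three-manifolds*, arXiv:math/0303109.
- **[RTZ]** M. Rupflin, P. Topping and M. Zhu, *Asymptotics of the Teichmüller harmonic map flow*, arXiv:1209.3783.
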